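\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\oB}{\overline{B}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Parabolic Surfaces and the Star Theorem of Gross}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross proved in 1918 that a germ of the inverse of a meromorphic function in the
plane can be continued along almost every ray. We show that the sets of exceptional
directions are exactly the $F_\sigma$ sets of measure zero, so that his theorem
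cannot be improved. For functions of finite order it can be improved, and we
characterize their exceptional sets up to a countable set. We then determine all
the stars of inverse functions and of implicit functions defined by entire
relations. For the latter, every direction can be exceptional.
\end{abstract}
\maketitle

\section{Introduction}\label{S:Intro}
An open simply-connected surface spread over the sphere is \emph{parabolic} if it is
equivalent to a pair $(\C,f)$, where $f$ is a non-constant meromorphic function.
The pull-back of the spherical metric turns it into an Aleksandrov surface, and the
type problem asks how parabolicity is reflected in the geometry of this surface. In
this paper we determine exactly what parabolicity says about the geodesics that
issue from one point.

We begin with some definitions. Let $\varphi$ be a holomorphic germ at $0$, and
identify the unit circle $\T$ with $\mathbb{R}/2\pi\mathbb{Z}$. For $\theta\in\T$
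let $\rho(\theta)\in(0,\infty]$ be the supremum of those $r$ for which $\varphi$ has
a holomorphic continuation along $[0,re^{i\theta}]$. The \emph{star} and the
\emph{exceptional set} of $\varphi$ are
\[
 G(\varphi):=\{re^{i\theta}:0\le r<\rho(\theta)\},\qquad
 E(\varphi):=\{\theta:\rho(\theta)<\infty\}.
\]
We call $\varphi$ an \emph{inverse germ} of $f$ if $f(\varphi(w))=w$. Meromorphic
functions are always defined in the whole plane. The continuations of an inverse
germ along rays are the geodesics of $(\C,f)$ that start at $\varphi(0)$.

\begin{theorem}[Gross \cite{Gr}; see \cite{Ne}]\label{T:Gross}
The exceptional set of an inverse germ of a meromorphic function has Lebesgue
measure zero.
\end{theorem}

This is one of the oldest criteria for hyperbolicity. Whether the estimate of the
exceptional set can be improved is recorded as an open question in Eremenko's survey
\cite[\S3]{Er1}. The closest result we know is an example of Volkovyskii
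\cite[Theorem~17]{Vo} in which $E(\varphi)$ has the power of the continuum. His
construction can only give sets of logarithmic capacity zero. It is also known that
the set of asymptotic values can be any analytic set, even for functions of slow
growth \cite{He}, \cite{CDG}, but these results do not make the values accessible
along straight lines from one point. Our first theorem answers the question.

\begin{theorem}\label{T1}
For a set $E\subseteq\T$ the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $E$ is the exceptional set of an inverse germ of a meromorphic function;
\item $E$ is the exceptional set of an inverse germ of an entire function without
critical points;
\item $E$ is an $F_\sigma$ set of measure zero.
\end{enumerate}
\end{theorem}

The answer changes when the growth of $f$ is restricted. An entire function of
finite order has finitely many asymptotic values by the Denjoy--Carleman--Ahlfors
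theorem, so its exceptional sets are countable. To treat meromorphic functions, let
$\Dy_n$ be the family of dyadic arcs $[2\pi j2^{-n},2\pi(j+1)2^{-n})$. We say that
$E\subseteq\T$ is \emph{light} if the dyadic arcs can be given weights $\tau(I)>0$
such that
\begin{align*}
 &\text{(W1)}\quad \sum_{I\in\Dy_n}\tau(I)\le1\quad\text{for every }n,\\
 &\text{(W2)}\quad \sum_{I\ni\theta}\frac{|I|}{\tau(I)}<\infty\quad
   \text{for every }\theta\in E.
\end{align*}

\begin{theorem}\label{T2}
\emph{(a)} The exceptional set of an inverse germ of a meromorphic function of
finite order is a light $F_\sigma$ set.

\emph{(b)} If $E$ is a light $F_\sigma$ set and $\beta>0$, then some meromorphic
function of order less than $\beta$ has an inverse germ whose exceptional set is the
union of $E$ and a countable set.
\end{theorem}

A countable union of light sets is light, since one can take a convex combination of
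the weights. If $E$ meets $N_n$ arcs of $\Dy_n$ and
\begin{equation}\label{E:BC}
 \sum_n 2^{-n}N_n<\infty,
\end{equation}
then $E$ is light: give each of these arcs the weight $1/(2N_n)$. The compact sets
satisfying \eqref{E:BC} are the Beurling--Carleson sets. Sums like (W2), with a
measure in place of $\tau$, occur in the theory of these sets (see \cite{IN}), and
so does the integral test below.

\begin{corollary}\label{Cor}
Let $h$ be continuous and increasing, with $h(0)=0$ and $h(t)/t$ non-increasing. The
Hausdorff measure $\mathcal H^h$ vanishes on the exceptional sets of all inverse
germs of meromorphic functions of finite order if and only if
\[
 \int_0^1\frac{dt}{h(t)}=\infty .
\]
\end{corollary}

Thus for finite order, length can be replaced in Theorem~\ref{T:Gross} by the gauge
$t\log(1/t)$, but not by $t\log^{1+\epsilon}(1/t)$.

\begin{proof}
Put $a_n:=|I|/h(|I|)$ for $I\in\Dy_n$. Then $a_n/2\le a_{n+1}\le a_n$, and the
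integral converges exactly when $\sum a_n$ does.

Let $E$ be a light $F_\sigma$ set with $\mathcal H^h(E)>0$. By Frostman's lemma
\cite{Ca} there is a probability measure $m$ with $m(I)\le Ch(|I|)$, carried by a
subset of $E$ on which the sum in (W2) is bounded. By (W1) and the Cauchy--Schwarz
inequality,
\[
 1\le\sum_{I\in\Dy_n}\frac{m(I)\tau(I)}{|I|}\sum_{I\in\Dy_n}\frac{m(I)|I|}{\tau(I)}
  \le\frac{C}{a_n}\sum_{I\in\Dy_n}\frac{m(I)|I|}{\tau(I)} .
\]
Multiplying by $a_n$ and summing, we get $\sum a_n<\infty$.

Conversely, suppose $\sum a_n<\infty$. Let $e_n$ be the integer power of $2$ with
$a_n/a_0\le e_n<2a_n/a_0$. Starting from $\T$, keep both halves of each remaining
arc of $\Dy_n$ if $e_{n+1}=e_n$, and only the left half if $e_{n+1}=e_n/2$. The
closures decrease to a compact set $E$ with $N_n\le2^{n+1}e_n$, so $E$ is light. The
natural measure on $E$ gives $I\in\Dy_n$ a mass at most $2^{-n}/e_n\le Ch(|I|)$.
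Hence $\mathcal H^h(E)>0$, and Theorem~\ref{T2}(b) applies.
\end{proof}

We can also describe the stars themselves. Let $G\ne\C$ be a domain starlike with
respect to $0$, and let $p$ map the unit disc $\DD$ conformally onto $G$ with
$p(0)=0$ and $p'(0)>0$. Then
\begin{equation}\label{E:Herglotz}
 \frac{zp'(z)}{p(z)}=\int_\T\frac{\zeta+z}{\zeta-z}\,d\kappa(\zeta)
\end{equation}
for a unique probability measure $\kappa$, and every probability measure occurs. We
write $K(G):=\supp\kappa$. A germ $\varphi$ is called \emph{implicit} if
$H(w,\varphi(w))=0$ for some entire function $H\not\equiv0$ on $\C^2$.

\begin{theorem}\label{T3}
Let $G\neq\C$ be a domain starlike with respect to $0$.

\emph{(a)} $G$ is the star of an inverse germ of a meromorphic function if and only
if $K(G)$ has logarithmic capacity zero. The function can then be chosen entire and
without critical points.

\emph{(b)} $G$ is the star of an implicit germ if and only if $K(G)$ has Lebesgue
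measure zero.
\end{theorem}

If $\kappa$ is the natural measure on a middle-thirds Cantor set, then
\[
 p(z)=z\exp\Big(2\int\log\frac1{1-z\bar\zeta}\,d\kappa(\zeta)\Big)
\]
is bounded. Hence \emph{there is an implicit germ whose star is bounded}. Implicit
functions share the Iversen property with inverse functions, a fact that goes back
to Julia \cite{Ju}, and Eremenko \cite{Er2} asked whether they also satisfy the
theorem of Gross. The answer is therefore negative.

Ramification usually enters the type problem as a cause of hyperbolicity, as in the
theorems of Bonk and Eremenko \cite{BE} and Oh \cite{Oh}. The examples in
\cite[\S5]{Oh} and \cite{BMS} show that a heavily ramified surface may nevertheless
be parabolic. We make use of this freedom. We first embed the desired star in the
plane, and then complete it to a parabolic surface, adding as many sheets beside the
star as are needed. Section~\ref{S:Lemmas} provides the tools,
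Sections~\ref{S:Proof} and~\ref{S:Constr} deal with exceptional sets, and
Section~\ref{S:Stars} deals with stars.

\section{Preliminaries}
\subsection{Stars}\label{S:Basic}
The star $G(\varphi)$ is open, and $\varphi$ extends holomorphically to it. Thus
$\rho$ is lower semicontinuous, and $E(\varphi)=\bigcup_k\{\rho\le k\}$ is an
$F_\sigma$ set. Together with Theorem~\ref{T:Gross}, this shows that (a) implies (c)
in Theorem~\ref{T1}. It is trivial that (b) implies (a).

An inverse germ of $f$ is injective on its star. At the end $w_0$ of a finite ray,
its cluster set is connected and lies in $f^{-1}(w_0)\cup\{\infty\}$. So it tends
either to $\infty$ or to a critical point of $f$. The second case occurs in at most
countably many directions.

\subsection{Boundary behaviour}
We use the following classical results.

\begin{theorem}[Beurling; see \cite{Po}, Chap.~9]\label{T:Beu}
Let $\Psi$ be univalent in $\DD$ and let $Z\subset\C$ be countable. Outside a subset
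of $\T$ of capacity zero, $\Psi$ has a radial limit in $\C\setminus Z$.
\end{theorem}

\begin{theorem}[Evans, Fatou]\label{T:EF}
Let $K\subset\T$ be compact and non-empty.

\emph{(a)} If $K$ has capacity zero, then it carries a probability measure $\nu$
such that $\int\log|z-\zeta|^{-1}d\nu(\zeta)\to\infty$ as $z\to K$.

\emph{(b)} If $K$ has measure zero, then there is a function $u$ holomorphic near
$\overline\DD\setminus K$, with $\re u\ge2$ on this set, such that $\re u\to\infty$
as $z\to K$ in $\overline\DD$.
\end{theorem}

For (a) see \cite[\S5.5]{Ra}. For (b), let $(a_j,b_j)$ be the complementary arcs of
$K$, and choose positive $c_j\to\infty$ with $\sum c_j(b_j-a_j)<\infty$. Then take
the Herglotz integral of the function that equals
$2+c_j(b_j-a_j)((t-a_j)(b_j-t))^{-1/2}$ on $(a_j,b_j)$.

We also need Privalov's theorem \cite[Chap.~6]{Po}: a non-constant holomorphic
function in $\DD$ has a given angular limit, finite or infinite, only on a set of
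measure zero.

\subsection{Quasiregular maps}
See \cite{AIM} for the facts in this subsection. Our quasiregular maps have bounded
dilatation and are nowhere locally constant. If $q$ is $M$-quasiregular on an open
set, then there is an $M$-quasiconformal homeomorphism $\psi$ of $\C$, fixing $0$,
such that $q\circ\psi^{-1}$ is holomorphic (meromorphic, if $q$ has poles). We say
that $q$ is holomorphic \emph{in the coordinate $\psi$}. Both $\psi$ and $\psi^{-1}$
satisfy
\begin{equation}\label{E:QS}
 |\psi(z)|\le C(1+|z|)^M,\qquad
 \frac{|\psi(z')-\psi(z)|}{|\psi(z)|}\le C\Big(\frac{|z'-z|}{|z|}\Big)^{1/M}
\end{equation}
for $0<|z'-z|\le5|z|$.

\subsection{Notations}
The open disc with center $a$ and radius $r$ is $B(a,r)$, and $\oB(r)$ is the closed
disc with center $0$. We put $\jb z:=2+|z|$. A compact set is \emph{full} if its
complement is connected. The theorems of Runge and Mergelyan give polynomial
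approximation on such sets, in any coordinate $\psi$. The letters $c$ and $C$ denote
positive constants whose values may change.

\section{Three lemmas}\label{S:Lemmas}
An approximation to $f$, however good, may have a quite different star. The first two
lemmas therefore reproduce a given map exactly, after a change of variable. The
device of cutting off an approximation and correcting it by a quasiconformal map is
taken from \cite[Lemma~2.1]{BE}.

\begin{lemma}\label{L:Entire}
Let $F\ni0$ be a closed set such that $\oB(r)\cup(F\cap\oB(r'))$ is connected and
full whenever $0\le r<r'$. Let $q$ be quasiregular near $F$. Then $q=f\circ\psi$ on
$F$, where $f$ is entire and $\psi$ is a quasiconformal homeomorphism of $\C$. If
$q$ is locally injective, then $f$ can be chosen without critical points.
\end{lemma}

\begin{proof}
Put $g_0:=q$. Suppose $g_n$ is $M_n$-quasiregular on an open set
$U\supset F\cup\oB(n)$. We work in an $M_n$-quasiconformal coordinate in which $g_n$
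is holomorphic. Let $L:=\oB(n)\cup(F\cap\oB(n+2))$, and choose a closed Jordan
domain $V\subset U$ containing $L$ in its interior. Let $\chi$ be a smooth function,
supported in the interior of $V$, which equals $1$ near $L$ and vanishes near the
critical points of $g_n$ in $V\setminus L$. Let $P$ be a polynomial approximating
$g_n$ on $V$, and put
\begin{equation}\label{E:Cut}
 g_{n+1}:=P+\chi\,(g_n-P)
\end{equation}
on $B(0,n+3/2)$. This equals $g_n$ near $L$, so it extends by $g_n$ to a
neighborhood of $F\cup\oB(n+1)$. It is holomorphic off $\supp\nabla\chi$, and on
this compact set $g_n'\ne0$. If the approximation is close enough, $g_{n+1}$ is
therefore $(1+2^{-n})M_n$-quasiregular in the original coordinate.

The maps $g_n|_{F\cup\oB(n)}$ fit together to a quasiregular map of $\C$ that equals
$q$ on $F$. This gives the first statement. If $g_n$ is locally injective, we take
for $P$ a primitive of $e^Q$, where the polynomial $Q$ approximates $\log g_n'$ on
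$V$. Then $g_{n+1}$ is locally injective too.
\end{proof}

When poles are allowed we can control the growth. The next proof uses the
localization method of Vitushkin \cite{Vi}.

\begin{lemma}\label{L:Order}
Let $F\supset\oB(1)$ be closed, let $0<\epsilon<1/(4M^2)$, and let $q$ be
$M$-quasiregular in
\[
 N:=\{z:\dist(z,F)<c\jb z^{1-\epsilon}\}.
\]
Suppose that $q$ is injective on each component of $N\setminus F$. Suppose also that
for some $A$ we have $|q|\le\jb z^{A}$ in $N$, and that the Jacobian satisfies
$J_q\ge\jb z^{-A}$ a.e.\ in $N\setminus F$. Then $q=f\circ\psi$ on $F$, where $\psi$
is a quasiconformal homeomorphism of $\C$ and $f$ is meromorphic of order at most
$4M^2\epsilon$.
\end{lemma}

\begin{proof}
We pass to a coordinate in which $q$ is holomorphic, and keep the names $q$ and $F$.
Put $\gamma:=M^2\epsilon$ and
\[
 \delta(z):=c_0\jb z^{1-\gamma},\qquad d(z):=\dist(z,F)/\delta(z).
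\]
If $c_0\le1/100$ is small, then \eqref{E:QS} shows that $q$ is holomorphic in
$\{d<1\}$ and bounded there by a power of $\jb z$. If $1/8\le d(z)\le1/4$, then $q$
is univalent in $B(z,\delta(z)/10)$. By \eqref{E:QS} and the bound for the Jacobian,
the image of $B(z,\delta(z)/20)$ has area at least a negative power of $\jb z$. So
after increasing $A$, Koebe's distortion theorem gives
\begin{equation}\label{E:qbounds}
 |q|\le\jb z^A\ \text{ if } d<1,\qquad
 |q'|\ge\jb z^{-A}\ \text{ if } 1/8\le d\le1/4 .
\end{equation}

Let $\chi_1$ and $\chi_2$ be piecewise linear functions of $d$. The function
$\chi_1$ falls from $1$ to $0$ on $1/2\le d\le3/4$, and $\chi_2$ rises from $0$ to
$1$ on $1/8\le d\le1/4$. Then $|\nabla\chi_j|\le C/\delta$. Divide
$\{1/2\le d\le3/4\}$ into Borel sets $S_k\ni z_k$ with
$S_k\subset B(z_k,\delta_k/100)$, where $\delta_k:=\delta(z_k)$. Since $\delta$ is
$c_0$-Lipschitz, this can be done so that the number of $z_k$ in $\oB(r)$ is
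$O(\int_{\oB(2r)}\delta^{-2})=O(r^{2\gamma})$. Put
\[
 u_k(z):=\frac1\pi\int_{S_k}\frac{q\,\bar\partial\chi_1(\zeta)}{z-\zeta}\,dA(\zeta).
\]
Let $R_k$ be the sum of the first $m_k$ terms of the expansion of $u_k$ in powers of
$1/(z-z_k)$, where $m_k:=b+\lceil b'\log\jb{z_k}\rceil$. The integers $b$ and $b'$
will be large.

Suppose $|z-z_k|\ge\delta_k/10$, and put $x:=\delta_k/(100|z-z_k|)$. Then $x\le1/10$
and $x\le\jb{z_k}/\jb z$. Hence
\begin{equation}\label{E:Tail}
 |u_k(z)-R_k(z)|\le C\jb{z_k}^Ax^{m_k}\le C\jb{z_k}^{A+b-b'}\jb z^{-b}.
\end{equation}
This applies to every $k$ if $d(z)<1/3$. So for given $b$ we can choose $b'$ such
that $v:=\sum(u_k-R_k)$ converges locally uniformly off the points $z_k$, and is
holomorphic with $|v|\le\jb z^{-b}$ in $\{d<1/3\}$. Now put
\[
 g:=\chi_1q-\chi_2v .
\]
Then $g=q$ in $\{d<1/8\}$. Since $\bar\partial v=\bar\partial(\chi_1q)$ off the
points $z_k$, the function $g$ is meromorphic in $\{d>1/4\}$. On the remaining set,
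\eqref{E:qbounds} and Cauchy's estimate give $|\nabla(\chi_2v)|\le|q'|/10$ if $b$ is
large. Thus $g=f\circ\psi$, with $f$ meromorphic and $\psi$ $2$-quasiconformal.

It remains to estimate the order. By \eqref{E:QS}, $f$ has $O(r^{4\gamma}\log r)$
poles in $\oB(r)$, counted with multiplicity. Their canonical product $f_1$ thus has
order at most $4\gamma$. For large $j$ there is a circle
$|z|=r_j\in[2^j,2^{j+1}]$ at distance at least $1$ from all $z_k$. On it
$|g|\le\exp(Cj^2)$, by \eqref{E:Tail} and a direct estimate of the terms with
$|z-z_k|<\delta_k/10$. By \eqref{E:QS}, all points on the $\psi$-images of two
consecutive circles have comparable moduli. The maximum principle now shows that the
entire function $ff_1$ has order at most $4\gamma$, and the lemma follows.
\end{proof}

The third lemma says that on a given disc, the inverse of a function of finite order
can be obstructed only near a few values.

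\begin{lemma}\label{L:Few}
Let $f$ be meromorphic, non-constant and of finite order. There is a constant $A$
such that for every large $r$ one can find a set $\Sigma(r)\subset\C$ of at most
$r^A$ points with the following property. If $|z|\le r$ and
$w=f(z)\in\C\setminus\Sigma(r)$, then $f^{-1}$ has a branch in
$B(w,\dist(w,\Sigma(r))/6)$ that sends $w$ to $z$.
\end{lemma}

\begin{proof}
The differentiated Poisson--Jensen formula for $f'$ (see \cite[\S2.2]{Ha}) gives
\[
 \Big|\frac{f''(z)}{f'(z)}\Big|\le r^{A_1}+\sum_k\frac2{|z-c_k|},\qquad |z|\le3r .
\]
Here the $c_k$ are the zeros and poles of $f'$ in $\oB(4r)$, and there are at most
$r^{A_1}$ of them. Choose a circle $\Gamma$ about $0$, of radius between $r+1$ and
$2r$, at distance at least $r^{-A_1}$ from all $c_k$. Put $\eta:=r^{-2A_1-1}$, and
choose an $\eta/2$-net $\{\zeta_i\}$ of $O(r/\eta)$ points in $\Gamma$. In the
closure of $B_i:=B(\zeta_i,\eta)$ we have $|f'/f'(\zeta_i)-1|\le1/3$. Let
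$\Sigma(r)$ consist of the values $f(\zeta_i)$ and of the finite critical values of
$f|_{\oB(2r)}$.

Put $d:=\dist(w,\Sigma(r))/6$, and let $U$ be the component of $f^{-1}(B(w,d))$
containing $z$. Suppose $U$ contains a point $\zeta\in\Gamma$, and take $i$ with
$|\zeta-\zeta_i|\le\eta/2$. Then $U$ also contains a point $\zeta'\in\partial B_i$,
and
\[
 |f(\zeta)-f(\zeta_i)|\le2|f(\zeta)-f(\zeta')|<4d .
\]
This gives $|w-f(\zeta_i)|<5d$, which is impossible. So $U$ lies inside $\Gamma$ and
contains no critical point. Therefore $f:U\to B(w,d)$ is proper and unbranched,
hence conformal.
\end{proof}

\section{Proof of Theorem~\ref{T2}(a)}\label{S:Proof}
We apply the length-area method of Gross to each annulus separately, and use
Lemma~\ref{L:Few} to compare an exceptional ray with its neighbors.

We may assume that $\varphi(0)=0$ and $E(\varphi)\ne\emptyset$. Put
\[
 \widetilde G:=\{s+i\theta:e^s<\rho(\theta)\},\qquad \Phi(W):=\varphi(e^W),\qquad
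 d(W):=\dist(W,\partial\widetilde G).
\]
On $\widetilde G$ the function $d(s+i\theta)$ is non-increasing in $s$, and it tends
to $\infty$ as $s\to-\infty$. Since $\Phi$ is univalent and zero-free in every disc
in $\widetilde G$ of radius at most $1$, Koebe's theorem gives
\begin{equation}\label{E:Koebe}
 |\Phi'/\Phi|\le4/\min\{d,1\}.
\end{equation}
Let $\Lambda_n(\theta)$ be the integral of $|\Phi'/\Phi|^2(s+i\theta)$ over those $s$
for which $n-1<\log|\Phi(s+i\theta)|<n+2$. As $\varphi$ is injective,
\begin{equation}\label{E:Area}
 \int_\T\Lambda_n(\theta)\,d\theta\le6\pi .
\end{equation}

Take $A$ from Lemma~\ref{L:Few}, fix an integer $m$ with $2^m>e^{A+1}$, and let
$\eta_n$ be $40$ times the length of the arcs in $\Dy_{mn}$. For large $n$, call
$I\in\Dy_{mn}$ \emph{bad} if it comes within $30\eta_n$ of the argument of a
non-zero point of $\Sigma(e^{n+1})$. The total length of the bad arcs is
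$O(e^{-n})$. Define
\[
 \tau(I):=n^2|I|\ \text{ if $I$ is bad},\qquad
 \tau(I):=|I|+\int_I\Lambda_n\ \text{ otherwise}.
\]
By \eqref{E:Area}, the sums of $\tau(I)$ over $\Dy_{mn}$ are bounded.

Let $x\in E(\varphi)$ be a direction in which $\varphi$ tends to $\infty$. Let $s_n$
be the first $s$ with $|\Phi(s+ix)|=e^{n+1}$, and let $s_n'$ be the last $s<s_n$ with
$|\Phi(s+ix)|=e^n$. Then $\sum(s_n-s_n')<\infty$, because
$s_{n-1}\le s_n'<s_n<\log\rho(x)$. We claim that for large $n$ the arc
$I\in\Dy_{mn}$ containing $x$ satisfies
\begin{equation}\label{E:Claim}
 |I|/\tau(I)\le4(s_n-s_n')+n^{-2}.
\end{equation}
This is clear if $I$ is bad, so we assume that it is not.

We first show that $d(s_n+ix)>\eta_n$. If not, let $W=s+ix$, where $s\le s_n$ is the
least number with $d(s+ix)\le\eta_n$. Choose $W_0\in\partial\widetilde G$ with
$|W_0-W|=\eta_n$. By the minimality of $s$, we have $W_0-t\in\widetilde G$ for all
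$t>0$. So $e^{W_0}$ is the end of a ray of the star, and $\Phi$ cannot be extended
from $B(W,\eta_n)$ to $B(W,2\eta_n)$. With $w:=e^W$, the germ of $\varphi$ at $w$
therefore does not extend to $B(w,3\eta_n|w|)$. Since $|\varphi(w)|\le e^{n+1}$,
Lemma~\ref{L:Few} gives $\dist(w,\Sigma(e^{n+1}))\le18\eta_n|w|$. Then $I$ is bad, a
contradiction.

Now let $\theta\in I$ and $s_n'\le s\le s_n$. By \eqref{E:Koebe}, the numbers
$\log|\Phi(s+i\theta)|$ and $\log|\Phi(s+ix)|$ differ by at most $1/5$. Hence
\[
 \frac14\le\Big(\int_{s_n'}^{s_n}\Big|\frac{\Phi'}{\Phi}(s+i\theta)\Big|\,ds\Big)^2
 \le(s_n-s_n')\Lambda_n(\theta).
\]
Integration over $I$ gives \eqref{E:Claim}.

For $mn<j<m(n+1)$, share the weight of each arc of $\Dy_{mn}$ equally among its
subarcs in $\Dy_j$. Give arbitrary positive weights to the finitely many arcs not
yet treated, and divide all weights by a constant so that (W1) holds. By
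\eqref{E:Claim}, (W2) holds at $x$. The remaining exceptional directions form a
countable set, which is light. This completes the proof. \qed

\section{Construction of the Surfaces}\label{S:Constr}
We now reverse the argument of Section~\ref{S:Proof}. The plane will be shared among
narrow bundles of rays. A bundle that receives a large share, compared with its
width, advances only a little while $|z|$ is multiplied by a constant.

\begin{lemma}\label{L:Constr}
Let $\emptyset=A_0\subseteq A_1\subseteq\cdots$ be finite subsets of $\T$, with
union $A_\infty$. Let $\lambda_n\ge1$ be constant on each component of
$\T\setminus A_n$, with $\lambda_0=1$ and $\int_\T\lambda_n\le10$. Then
\begin{equation}\label{E:Eset}
 A_\infty\cup\Big\{\theta\notin A_\infty:\sum_n\frac1{\lambda_n(\theta)}<\infty\Big\}
\end{equation}
is the exceptional set of an inverse germ of an entire function. If for each
$n\ge1$ the set $A_n$ consists of the endpoints of the arcs in $\Dy_n$, then the
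same holds with a meromorphic function of arbitrarily small order.
\end{lemma}

\begin{proof}
\textbf{Step 1}. We embed a star in the plane. Fix $T\ge1$. Put
$\lambda(t,\theta):=1$ for $t\le0$ and $\lambda(t,\theta):=\lambda_n(\theta)$ for
$2nT\le t\le(2n+1)T$, and interpolate linearly in $t$ in between. For
$a\in A_{n+1}\setminus A_n$ choose disjoint intervals
$[t_a,t_a+\eta_a]\subset(2nT,2nT+1)$, where $\eta_a>0$ and the sum of all the
$\eta_a$ is at most $1$. In the dyadic case we take $\eta_a=4^{-n-1}$. Define
\begin{align*}
 s(t,\theta)&:=\int_0^t\frac{dt'}{\lambda(t',\theta)},\\
 \Theta(t,\theta)&:=\int_0^\theta\lambda(t,\theta')\,d\theta'
   +\sum_{a\in A_\infty\cap[0,\theta)}\min\{(t-t_a)^+,\eta_a\},
\end{align*}
and put $\ell(t):=\Theta(t,2\pi)$. Then $2\pi\le\ell\le11$. Since only one term of
the sum varies at a time, we also have $|\partial_t\Theta|\le21$.

Remove the slits $[t_a,\infty)\times\{a\}$ from the cylinder $\mathbb{R}\times\T$.
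On what remains, $\lambda$ and $s$ are continuous and locally independent of
$\theta$, and the two maps
\[
 w(t,\theta):=e^{s(t,\theta)+i\theta},\qquad
 z(t,\theta):=\exp\big(t+2\pi i\,\Theta(t,\theta)/\ell(t)\big)
\]
are injective. They agree for $t\le0$. Adding the origin to their images, we obtain
a starlike domain $G$ and a domain $\Omega$. Let $q:\Omega\to G$ be the
homeomorphism $z(t,\theta)\mapsto w(t,\theta)$. The coordinates $(t,\Theta)$ and
$\log z$ are locally bi-Lipschitz equivalent with an absolute constant, and
\begin{equation}\label{E:Diff}
 d\log w=\lambda^{-1}\big(dt+i(d\Theta-\partial_t\Theta\,dt)\big).
\end{equation}
So $q$ is quasiconformal, with an absolute bound for the dilatation.

\textbf{Step 2}. We extend $q$ to a neighborhood of $F:=\overline\Omega$. The
complement of $F$ consists of one domain $\Pi_a$ for each $a\in A_\infty$. In the
coordinates $x=t-t_a$, $y=\Theta-\Theta(t,a)$, it is given by
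\[
 0<y<\min\{x,\eta_a\}.
\]
The closures of these domains are disjoint and form a locally finite family. The map
$q$ extends continuously to $F$ and sends $\partial\Pi_a$ into the ray $\arg w=a$.

Let $\Pi:=\{0<y<\min\{x,1\}\}$. Fix a sense-reversing bi-Lipschitz embedding $\iota$
of a collar of $\partial\Pi$ in $\overline\Pi$, of constant width, into the
complement of $\Pi$, which is the identity on $\partial\Pi$. One can take $\iota$
piecewise linear, and equal to the usual reflection away from the two corners.
Scaling by $\eta_a$ gives a similar map $\iota_a$ for $\Pi_a$. At points of $\Pi_a$
close to $\partial\Pi_a$, where $\iota_a$ takes values in $\Omega$, we put
\[
 q:=e^{2ia}\,\overline{q\circ\iota_a}.
\]
The extended map is locally Lipschitz, hence $M$-quasiregular near $F$ for an
absolute constant $M$. It is injective on the part of its domain that lies in any
one $\Pi_a$.

\textbf{Step 3}. We complete the surface. Every point of $F$ is joined to $0$ in
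$F$, and every point of $\Pi_a$ is joined to $\infty$ in $\Pi_a$, by a curve on
which $|z|$ is monotone. Hence Lemma~\ref{L:Entire} applies, and $q=f\circ\psi$ on
$F$ with $f$ entire.

In the dyadic case, consider the range $2nT\le t\le2(n+1)T$. The domains $\Pi_a$
that occur there have $\eta_a\ge4^{-n-1}$. Since $\lambda\ge1$, their mutual
distances in the coordinate $\log z$ are at least $c2^{-n}$ there. So $q$ is defined
within logarithmic distance $c4^{-n}\ge c|z|^{-1/T}$ of $F$. Moreover
$\lambda\le C2^n$ and $0\le s\le t$. By \eqref{E:Diff} we get $|q|\le C\jb z$ and
$J_q\ge c\jb z^{-3}$. For large $T$, Lemma~\ref{L:Order} now gives $q=f\circ\psi$ on
$F$ with $f$ meromorphic of order at most $4M^2/T$.

\textbf{Step 4}. In both cases $\varphi:=\psi\circ(q|_\Omega)^{-1}$ is a branch of
$f^{-1}$ in $G$. If $\theta\notin A_\infty$, then $\varphi(w(t,\theta))\to\infty$ as
$t\to\infty$. Hence $\log\rho(\theta)=s(\infty,\theta)$, and this number lies
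between $T\sum1/\lambda_n(\theta)$ and $2T\sum1/\lambda_n(\theta)$. If
$a\in A_\infty$, then $z(t,a)$ tends to the tip of $\Pi_a$ as $t\uparrow t_a$. The
two sides of $\Pi_a$ have the same image near the tip, so $\psi$ maps the tip to a
critical point of $f$. Thus $a$ is exceptional, and $E(\varphi)$ is the set
\eqref{E:Eset}.
\end{proof}

The next lemma prevents unwanted exceptional directions.

\begin{lemma}\label{L:Weights}
Let $E$ be the union of compact sets $E_1\subseteq E_2\subseteq\cdots$, and let the
sets $A_n$ be as above. Suppose that for $1\le k\le n$ we are given sets
$F_{k,n}\supseteq E_k$, with boundary in $A_n$, which lie within distance
$2\pi2^{-n}$ of $E_k$. Suppose also that $\mu_n\ge0$ is constant on the components
of $\T\setminus A_n$, that $\int\mu_n\le1$, and that $\sum1/(1+\mu_n)<\infty$ on
$E\setminus A_\infty$. Then the $\lambda_n$ can be chosen so that the set
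\eqref{E:Eset} is $E\cup A_\infty$.
\end{lemma}

\begin{proof}
For $n\ge1$ let $k_n(\theta)\in[1,n]$ be the integer part of
$\sum_{j<n}1/\lambda_j(\theta)$. Put $\lambda_n(\theta):=1+\mu_n(\theta)$ if
$\theta\in F_{k_n(\theta),n}$, and $\lambda_n(\theta):=1$ otherwise. By induction
these functions satisfy the assumptions of Lemma~\ref{L:Constr}.

Let $\theta\notin A_\infty$. If $\sum1/\lambda_n(\theta)$ converges, then for large
$n$ the number $k_n(\theta)$ is a constant $k$ and $\lambda_n(\theta)>1$. So
$\theta\in F_{k,n}$ for all large $n$, which forces $\theta\in E_k$. If the series
diverges, then $k_n(\theta)\to\infty$. In this case $\theta\in E$ would give
$\lambda_n(\theta)=1+\mu_n(\theta)$ for large $n$, contrary to divergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}(b)]
Write $E=\bigcup E_k$ as in Lemma~\ref{L:Weights}. Let $A_n$ be the set of endpoints
of the arcs in $\Dy_n$, and let $F_{k,n}$ be the union of the closures of those arcs
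that meet $E_k$. Put $\mu_n:=\tau(I)/|I|$ on $I\in\Dy_n$. Now apply
Lemmas~\ref{L:Weights} and~\ref{L:Constr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Section~\ref{S:Basic} it remains to show that (c) implies (b). If $E$ is empty we
take $f(z)=z$. Otherwise write $E=\bigcup E_k$ as before. Since $E_n$ is compact and
has measure zero, there is $m_n\ge n$ such that the arcs $I\in\Dy_{m_n}$ with
$\overline I\cap E_n\ne\emptyset$ have total length at most $n^{-2}$.

For $k\le n$ and $I\in\Dy_{m_n}$, take the smallest closed subarc of $\overline I$
that contains $\overline I\cap E_k$. It may be a point or empty. Let $F_{k,n}$ be
the union of these subarcs over all $I$. Let $A_n$ consist of $A_{n-1}$ and the
endpoints of the subarcs for all $k\le n$. Then $A_\infty\subseteq E$. Let $\mu_n$
be $n^2$ on $F_{n,n}$ and $0$ elsewhere. By Lemmas~\ref{L:Weights}
and~\ref{L:Constr}, $E$ is the exceptional set of an inverse germ of an entire
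function. By Theorem~\ref{T3}(a), whose proof below is independent of this section,
an entire function without critical points has an inverse germ with the same star.
\end{proof}

\section{Stars and Implicit Functions}\label{S:Stars}
In this section we prove Theorem~\ref{T3}. Let $p:\DD\to G$ be as in
\eqref{E:Herglotz}, and write $K=K(G)$. By \eqref{E:Herglotz}, an open arc is
disjoint from $K$ exactly when $p$ extends holomorphically across it and has
constant argument on it.

\begin{lemma}\label{L:Free}
Let $G$ be the star of a germ $\varphi$ whose graph lies in an analytic curve
$\mathcal V\subset\C^2$. Suppose that $(p,\varphi\circ p)$ has the radial limit
$(w_0,z_0)\in\C^2$ at $\zeta\in\T$, and that near this point $\mathcal V$ is the
graph of a holomorphic function $z=\varphi_0(w)$. Then $\zeta\notin K$.
\end{lemma}

\begin{proof}
We have $w_0\in\partial G$. Let $R$ be a small open rectangle about $w_0$ in polar
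coordinates. For $r$ near $1$ the points $p(r\zeta)$ lie in one component $U$ of
$G\cap R$, and $\varphi=\varphi_0$ in $U$. If a ray meets $U$, then $\varphi_0$
continues $\varphi$ along it through the whole of $R$. So $U$ is a subrectangle
bounded by two rays. The point $w_0$ lies on a radial side of $U$, and this side is
contained in $\partial G$. By the reflection principle, $p^{-1}|_U$ extends
conformally across this side and maps it onto an open arc containing $\zeta$. On
this arc $\arg p$ is constant.
\end{proof}

Let $K'$ be the union of $K$ and the zeros of $p'$ on $\T\setminus K$. This set is
compact, and $K'\setminus K$ is countable. Put $Y:=\overline\DD\setminus K'$.

\begin{lemma}\label{L:Block}
If $u$ is holomorphic in $\DD$ and $u(z)\to\infty$ as $z\to K'$, then the star of
$u\circ p^{-1}$ is $G$.
\end{lemma}

\begin{proof}
Near a point of $\T\setminus K'$, the level curve of $\arg p$ through that point is
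an arc of $\T$. So the preimage in $\DD$ of a bounded ray of $G$ can accumulate on
$\T$ only at points of $K'$. Hence $u\circ p^{-1}$ tends to $\infty$ at the end of
every such ray.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(a)]
Let $G$ be the star of an inverse germ $\varphi$ of $f$. By Theorem~\ref{T:Beu},
outside a set of capacity zero the univalent function $\varphi\circ p$ has a finite
radial limit which is neither a pole nor a critical point of $f$.
Lemma~\ref{L:Free}, applied to the curve $w=f(z)$, shows that $K$ has capacity zero.

Conversely, suppose that $K$, and hence $K'$, has capacity zero. Take the measure
$\nu$ of Theorem~\ref{T:EF}(a) for $K'$, and put
\[
 \Psi(z):=z\exp\int\log\frac1{1-z\bar\zeta}\,d\nu(\zeta).
\]
This function is holomorphic near $Y$ and tends to $\infty$ at $K'$. On $Y$,
\[
 \re\frac{z\Psi'(z)}{\Psi(z)}=\re\int\frac{d\nu(\zeta)}{1-z\bar\zeta}\ge\frac12 .
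\]
So $\Psi$ is univalent and starlike in $\DD$. Moreover $\arg\Psi(re^{it})-t/2$ is
non-decreasing in $t$, and therefore $\Psi$ is injective on $Y$. Thus $\Psi$ maps
$Y$ homeomorphically onto a closed starlike set $F$, and $\Psi'\ne0$ on $Y$. It
follows that $q:=p\circ\Psi^{-1}$ extends to a locally univalent function near $F$.
Lemma~\ref{L:Entire} gives $p=f\circ\psi\circ\Psi$, where $f$ is entire and has no
critical points. Then $\psi\circ\Psi\circ p^{-1}$ is a branch of $f^{-1}$, and its
star is $G$ by Lemma~\ref{L:Block}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(b)]
Let $G$ be the star of an implicit germ $\varphi$, and let $\mathcal V=\{H=0\}$. For
all $w_0$ outside a countable set, the fiber of $\mathcal V$ over $w_0$ is discrete,
and $\mathcal V$ is a graph near each of its points. By Privalov's theorem, the
angular limit of $p$ is such a value $w_0$ at almost every $\zeta$. The cluster set
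of $\varphi\circ p$ in a Stolz angle at $\zeta$ is connected, so it is a single
point. This point is finite for almost every $\zeta$, again by Privalov's theorem.
By Lemma~\ref{L:Free}, $K$ has measure zero.

Conversely, suppose $K$ has measure zero, and let $u_0$ be the function of
Theorem~\ref{T:EF}(b) for $K'$. The set $Y$ is closed in the starlike domain
\[
 X:=\C\setminus\{r\zeta:r\ge1,\ \zeta\in K'\}.
\]
We will change the conformal structure of $X$ off $Y$, and construct a proper
holomorphic map $(g,u):X\to\C^2$ with $g=p$ and $|u-u_0|\le1$ on $Y$. This suffices.
Indeed, the image is an analytic curve by Remmert's proper mapping theorem, and
every analytic curve in $\C^2$ is the zero set of an entire function. So
$u\circ p^{-1}$ is implicit, and its star is $G$ by Lemma~\ref{L:Block}.

Exhaust $X$ by compact starlike sets $D_n\subset D_{n+1}^\circ$ whose radial
functions are positive, continuous and piecewise linear. We arrange that
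$D_0\subset\DD$ and that $|u_0|>n+1$ on $Y\setminus D_n^\circ$. Let $\|\cdot\|$ be
the maximum norm in $\C^2$, and put $g_0:=p$. Suppose that $g_n$ and $u_n$ are
holomorphic near $Y\cup D_n$ in a quasiconformal coordinate $\psi_n$, and that
\[
 g_n=p\ \text{ and }\ |u_n-u_0|\le1-2^{-n}\ \text{ on }Y,\qquad
 \|(g_n,u_n)\|>n\ \text{ on }\partial D_n .
\]
Polynomials and derivatives will be taken in the coordinate $\psi_n$, while the
geometric terms refer to the original plane. Let $L:=D_n\cup(Y\cap D_{n+2})$ and
$V:=(1+\epsilon)L$. If $\epsilon$ is small, there is a number $b>n$ such that
\[
 \|(g_n,u_n)\|>b\ \text{ on }V\setminus D_n^\circ,\qquad
 |u_n|>b+1\ \text{ on }V\cap\partial D_{n+1}.
\]

\textbf{Step 1}. We claim that $(g_n,u_n)$ can be approximated on $V$ by pairs of
polynomials $(P,Q)$ with
\begin{equation}\label{E:Push}
 \|(P,Q)\|>b\ \text{ on }D_{n+1}\setminus D_n^\circ,\qquad
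 \|(P,Q)\|>b+1\ \text{ on }\partial D_{n+1}.
\end{equation}
We follow a method of Alarc\'on and L\'opez \cite{AL}. Cut the closure of
$D_{n+1}\setminus V$ by finitely many radial segments into closed cells. Make them
so narrow that on the inner side of each cell one of the two functions has modulus
greater than $b$, and assign the cell to that function. The cells that meet
$V\cap\partial D_{n+1}$ are assigned to the second function. Extend both functions
continuously along the segments, so that a function whose modulus starts above $b$
stays above $b$ and ends above $b+1$. Mergelyan's theorem, applied on the union $V'$
of $V$ and the segments, gives polynomials $(P_0,Q_0)$ satisfying the same
inequalities.

In each cell, the assigned polynomial alone satisfies the inequalities
\eqref{E:Push} near $V'$. So it satisfies them, with a margin, outside a closed
Jordan domain in the cell that is disjoint from $V'$. Call this domain the
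\emph{core} of the cell. By Runge's theorem, choose $P$ close to $P_0$ on $V$ and on
the cells of the first function, with $|P|>b+1$ on the cores of the other cells.
This is possible because the union of these sets is full. Choose $Q$ in the same
way, with the roles reversed. Then \eqref{E:Push} holds.

\textbf{Step 2}. We restore the equality $g=p$ on $Y$. Fix $\chi$ as in the proof of
Lemma~\ref{L:Entire}, and fix an open set $O\supset D_{n+1}$ with closure in
$D_{n+2}^\circ$. On $O$, define $g_{n+1}$ by \eqref{E:Cut} and put
$\tilde u:=Q+\chi(u_n-Q)$. These functions equal $g_n$ and $u_n$ near $L$, so they
extend to a neighborhood of $Y\cup D_{n+1}$. They are holomorphic off
$S:=O\cap\supp\nabla\chi$, and $\overline S$ is disjoint from $Y\cup D_n$. On $S$ put
\[
 \mu:=\bar\partial g_{n+1}/\partial g_{n+1},\qquad
 \alpha:=\bar\partial\tilde u-\mu\,\partial\tilde u,
\]
and let $\mu=\alpha=0$ elsewhere. Both tend to zero uniformly as the approximation
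in Step~1 improves.

Let $\mathcal C$ and $\mathcal B$ be the Cauchy and Beurling transforms. The function
$(1-\mu\mathcal B)^{-1}\alpha$ vanishes off $S$ and is small in $L^4$. Hence
$v:=\mathcal C(1-\mu\mathcal B)^{-1}\alpha$ is uniformly small on $\C$, and it
solves $\bar\partial v-\mu\,\partial v=\alpha$. So $g_{n+1}$ and
$u_{n+1}:=\tilde u-v$ are both holomorphic in a coordinate $\psi_{n+1}$ whose
Beltrami coefficient with respect to $\psi_n$ is $\mu$. If the approximation is
close enough, then $|u_{n+1}-u_n|\le2^{-n-1}$ on $Y\cup D_n$, and
$(g_{n+1},u_{n+1})$ satisfies \eqref{E:Push} with $n$ in place of $b$. This
completes the induction.

The coordinates $\psi_n|_{D_n^\circ}$ define a conformal structure on $X$ which is
the standard one on $\DD$. The limits $g$ and $u$ are holomorphic in this structure,
and $\|(g,u)\|\ge n-1$ on $D_{n+1}\setminus D_n$. So $(g,u)$ is proper, and the
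theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} A.~Alarc\'on and F.~J.~L\'opez, \emph{Minimal surfaces in
$\mathbb R^3$ properly projecting into $\mathbb R^2$}, J. Differential Geom.
\textbf{90} (2012), 351--381.

\bibitem{AIM} K.~Astala, T.~Iwaniec and G.~Martin, \emph{Elliptic Partial
Differential Equations and Quasiconformal Mappings in the Plane}, Princeton Univ.
Press, 2009.

\bibitem{BMS} I.~Benjamini, S.~Merenkov and O.~Schramm, \emph{A negative answer to
Nevanlinna's type question and a parabolic surface with a lot of negative
curvature}, Proc. Amer. Math. Soc. \textbf{132} (2004), 641--647.

\bibitem{BE} M.~Bonk and A.~Eremenko, \emph{Covering properties of meromorphic
functions, negative curvature and spherical geometry}, Ann. of Math. \textbf{152}
(2000), 551--592.

\bibitem{CDG} A.~Cant\'on, D.~Drasin and A.~Granados, \emph{Asymptotic values of
meromorphic functions of finite order}, Indiana Univ. Math. J. \textbf{59} (2010).

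\bibitem{Ca} L.~Carleson, \emph{Selected Problems on Exceptional Sets}, Van
Nostrand, 1967.

\bibitem{Er1} A.~Eremenko, \emph{Geometric theory of meromorphic functions},
arXiv:2110.07669.

\bibitem{Er2} A.~Eremenko, \emph{Singularities of implicit functions}, in his online
collection of unsolved problems, Purdue University.

\bibitem{Gr} W.~Gross, \emph{\"Uber die Singularit\"aten analytischer Funktionen},
Monatsh. Math. Phys. \textbf{29} (1918), 3--47.

\bibitem{Ha} W.~K.~Hayman, \emph{Meromorphic Functions}, Clarendon Press, 1964.

\bibitem{He} M.~Heins, \emph{The set of asymptotic values of an entire function},
Proc. Twelfth Scandinavian Math. Congress (Lund, 1953), 56--60.

\bibitem{IN} O.~Ivrii and A.~Nicolau, \emph{Beurling--Carleson sets, inner functions
and a semilinear PDE}, Anal. PDE \textbf{17} (2024).

\bibitem{Ju} G.~Julia, \emph{Sur le domaine d'existence d'une fonction implicite
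d\'efinie par une relation enti\`ere $G(x,y)=0$}, Bull. Soc. Math. France
\textbf{54} (1926), 26--37.

\bibitem{Ne} R.~Nevanlinna, \emph{Analytic Functions}, Springer, 1970.

\bibitem{Oh} B.-G.~Oh, \emph{Aleksandrov surfaces and hyperbolicity},
arXiv:math/0311054.

\bibitem{Po} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer,
1992.

\bibitem{Ra} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge
Univ. Press, 1995.

\bibitem{Vi} A.~G.~Vitushkin, \emph{The analytic capacity of sets in problems of
approximation theory}, Russian Math. Surveys \textbf{22} (1967), 139--200.

\bibitem{Vo} L.~I.~Volkovyskii, \emph{Investigations on the type problem for a
simply connected Riemann surface} (Russian), Trudy Mat. Inst. Steklov \textbf{34}
(1950).
\end{thebibliography}
\end{document}
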